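\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\roundup}[1]{\lceil{#1}\rceil}
\newcommand{\rounddown}[1]{\lfloor{#1}\rfloor}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
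\numberwithin{equation}{section}

\title[Minimal $n$-folds of bounded local index]{On explicit birational geometry for minimal $n$-folds of bounded local index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a minimal projective $n$-fold of general type, and let $R\geq 2$ bound the Cartier index of $K_X$ at each single point. We prove that the canonical stability index of $X$ is at most $2^{O(n)}R\log R$, with explicit constants. The exponent of $R$ is optimal. In particular, a doubly exponential stability index, or a doubly exponentially small volume, forces a singular point of doubly exponential index. We also treat polarized Calabi--Yau and Fano varieties. The main tool is a gap theorem for non-negative quasi-polynomials.
\end{abstract}
\maketitle

\section{Introduction}

The explicit theory of varieties of general type asks how many canonical forms must be multiplied together before they recover the variety. For minimal models which are Gorenstein, or whose canonical system is large, the answer is linear in the dimension. For arbitrary minimal models it can be doubly exponential. The purpose of this paper is to show that one local invariant accounts for the difference, up to a singly exponential factor and a logarithm. We work over $\bC$.

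Let $X$ be a minimal projective $n$-fold of general type, $n\geq2$. Thus $X$ is $\bQ$-factorial and terminal, and $K_X$ is nef and big. We write $P_m(X)=h^0(X,mK_X)$ and $\Vol(X)=K_X^n$. The {\it canonical stability index} $r_s(X)$ is the least positive integer $p$ such that $|mK_X|$ gives a birational map for every $m\geq p$. One has $\Vol(X)\geq r_s(X)^{-n}$. Let $r_n$ be the supremum of $r_s(X)$, and $v_n$ the infimum of $\Vol(X)$, over all such $X$.

For a $\bQ$-Cartier Weil divisor $L$ on a normal variety, let $r_x(L)$ be the least positive integer $r$ such that $rL$ is Cartier at the point $x$. We distinguish the {\it local index} from the {\it global index}:
$$R(L):=\max_x\, r_x(L),\qquad I(L):=\operatorname{lcm}_x\, r_x(L).$$
For $L=K_X$ we write $R(X)$ and $I(X)$. For instance, Iano-Fletcher's threefold $X_{46}\subset\bP(4,5,6,7,23)$ \cite{IF} has $R=7$, $I=420$ and $r_s=27$.

The following results form the background to this paper.
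\begin{itemize}
\item[$\circ$] Hacon--M\textsuperscript{c}Kernan \cite{HM}, Takayama \cite{Tak} and Tsuji \cite{Tsu} proved that $r_n$ is finite. Their arguments give no explicit bound. It is known that $r_2=5$ \cite{Bom} and $27\leq r_3\leq57$ \cite{IF,Chen18}.
\item[$\circ$] Esser--Totaro--Wang \cite{ETW} proved that $r_n\geq2^{2^{(n-2)/2}}$, and that $v_n<2^{-2^{n/2}}$ for $n\geq3$.
\item[$\circ$] Chen--Esser--Wang \cite{CEW} found the optimal bounds for $r_s(X)$ when the canonical image has dimension at least $n-1$. These bounds are linear in $n$.
\item[$\circ$] In terms of the global index, bounds linear in $I(X)$ follow from \cite{Kol93,AS,EKL}; see \cite{Chen01} for threefolds. Han \cite[Theorem 1.3 and Corollary 5.9]{Han} recently obtained bounds which are also linear in $n$.
\end{itemize}

The global index collects contributions from singular points which have nothing to do with one another. The evident bound for it in terms of $R=R(X)$ is $\operatorname{lcm}(1,\dots,R)=e^{(1+o(1))R}$, so the last group of results gives estimates exponential in $R$. We prove an almost linear one.

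\begin{thm}\label{main}
Let $X$ be a minimal projective $n$-fold of general type, $n\geq2$, and let $R\geq2$ be an integer with $R(X)\leq R$. Then:
\begin{itemize}
\item[(1)] $r_s(X)\leq 90\,(n+2)^3\,2^n\,R\,\log_2\big((n+1)R\big)$;
\item[(2)] $P_m(X)>0$ for some integer $m$ with $2\leq m<\frac12\big((n+3)R+1\big)$.
\end{itemize}
\end{thm}

Example \ref{ex1} has $r_s(X)\geq R(X)$, with $R(X)$ doubly exponential in $n$. Hence there is no bound of the shape $\exp(n^{O(1)})R^{1-\varepsilon}$ with $\varepsilon>0$. On that example, (1) is sharp up to a factor $2^{O(n)}$.

Read in the opposite direction, the theorem says that the behaviour found in \cite{ETW} is always accompanied by one very bad point.

\begin{cor}\label{cor}
Let $X$ be as above, and let $\rho\geq1$ be a real number with $\rho\leq r_s(X)$; for example $\rho=\Vol(X)^{-1/n}$ when $\Vol(X)\leq1$. Then
$$\max\{2,R(X)\}\geq\frac{\rho}{90\,(n+2)^3\,2^n\log_2((n+1)\rho)}.$$
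In particular, as $n\to\infty$, every minimal $n$-fold with $r_s(X)=r_n$ has a point at which $K_X$ has index at least $r_n^{\,1-o(1)}$.
\end{cor}

Theorem \ref{main}(1) is a case of a statement on polarized varieties, in which the singularities are only assumed to be normal.

\begin{thm}\label{pol}
Let $X$ be a normal projective $n$-fold and $L$ a nef and big $\bQ$-Cartier Weil divisor on $X$. Assume that $|qL-K_X|\neq\emptyset$ for some $q\in\{-1,0,1\}$. Let $R\geq2$ be an integer with $R(L)\leq R$, and put
$$N:=90\,(n+1)\,2^n\,R\,\log_2\big((n+1)R\big).$$
Then:
\begin{itemize}
\item[(1)] the elements of degree at most $N$ generate the fraction field of the ring $\bigoplus_{m\geq0}H^0(X,mL)$;
\item[(2)] if $X$ is not ruled, $|mL|$ gives a birational map for all $m\geq(n+2)^2N$;
\item[(3)] in every case, $|mL|$ gives a birational map for all $m\geq(n+2)N^2$.
\end{itemize}
\end{thm}

Part (2) covers $L=K_X$ on a minimal variety of general type, and any nef and big Weil divisor on a variety with canonical singularities and $K_X\sim0$. Part (3) covers $L=K_X$ and $L=-K_X$ whenever these are nef and big. The exponent $2$ of $R$ in (3) is optimal, by Example \ref{ex2}. For $\epsilon$-lc varieties, birationality bounds are due to Birkar \cite{Bir}, and bounds polynomial in $1/\epsilon$ to Bie--Du--Yu \cite{BDY}. The exponents above do not depend on $n$, and the constants are singly exponential.

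\begin{rem} We note the limits of these results and the origin of the methods.
\begin{itemize}
\item[$\circ$] We do not determine $r_n$ or $v_n$, and we give no bound for $R(X)$ in terms of $n$. We do not know whether the factor $2^n$ or the logarithm is needed. When $I(X)$ is comparable to $R(X)$, the bounds of \cite{Han} are better.
\item[$\circ$] Producing sections from the fact that a Hilbert polynomial has few zeros is a classical device of Shokurov and Koll\'ar \cite{Kol93}. For a Weil divisor one only has a quasi-polynomial, and we replace the counting of zeros by positivity and a spectral gap. For the classical relation between spectral gaps and sign changes, see \cite{EN}. The test function of Subsection \ref{nonvan} is of Beurling--Selberg type.
\item[$\circ$] Lifting adjoint sections from the fibres of pencils goes back to Koll\'ar \cite{Kol86}, and is also the mechanism of \cite[Theorem 2.1]{CEW}. We apply it on the cone over $X$, where the polarization becomes effective. We then return to $X$ by a torus action, built from characters in the spirit of Freiman homomorphisms.
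\end{itemize}
\end{rem}

\bigskip
The following conventions are used throughout.
\begin{itemize}
\item[$\circ$] For a Weil divisor $D$ on a normal variety $V$, we view $H^0(V,D)$ as a space of rational functions, and $H^0(V,K_V+D)$ as a space of rational forms of top degree.
\item[$\circ$] A variety is {\it ruled} if it is birational to a product with $\bP^1$.
\item[$\circ$] For a polynomial $\psi(x)=\sum\psi_ix^i$ and a function $g:\bZ\to\bC$, we put $(\psi g)(t):=\sum\psi_i\,g(t+i)$ and $\|\psi\|:=\sum|\psi_i|$.
\end{itemize}

\section{A gap theorem for quasi-polynomials}

\begin{defn}
Let $\mathcal Z_R$ be the set of roots of unity of order at most $R$. A function $g:\bZ\to\bC$ has {\it type $(d,R)$} if
$$g(t)=\sum_{\zeta\in\mathcal Z_R}q_\zeta(t)\,\zeta^t$$
with polynomials $q_\zeta$ of degree less than $d$.
\end{defn}

Such functions form a space of dimension about $dR^2$, so one of them can vanish at about $dR^2$ consecutive integers. A non-negative one cannot.

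\begin{thm}\label{gap}
Let $d,R\geq2$ be integers and $T:=\rounddown{22\,dR\log_2(dR)}$. Let $g\not\equiv0$ be a real function of type $(d,R)$ with $g(t)\geq0$ for all $t\geq a$. Then $g$ does not vanish at $T$ consecutive integers $\geq a$.
\end{thm}

\begin{proof}
After a translation, suppose that $g(t)\geq0$ for $t\geq0$ and $g(t)=0$ for $0\leq t<T$. We show that $g\equiv0$. Put $g_\zeta(t):=q_\zeta(t)\zeta^t$, and note that $(x-\zeta)^d$ annihilates $g_\zeta$. Set
$$\mu:=\max\{g(t): 0\leq t\leq8dR^2\}.$$
\smallskip

{\bf Step 1.} {\it We have $|q_\zeta(t)|\leq172^d\mu$ for all $\zeta$ and all $0\leq t\leq9dR^2$.}

The arguments of distinct elements of $\mathcal Z_R$ are at distance at least $R^{-2}$ in $\bR/\bZ$. For $\delta$-spaced points $\theta_j\in\bR/\bZ$, the Montgomery--Vaughan form of Hilbert's inequality \cite[Theorem 1]{MV} gives
$$\sum_{t=0}^{M-1}\Big|\sum_jc_je^{2\pi\sqrt{-1}\,t\theta_j}\Big|^2\geq(M-\delta^{-1})\sum_j|c_j|^2 .$$
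Take $M=2R^2$. It follows that evaluation on $\mathcal Z_R$ is a surjective map on the polynomials of degree less than $2R^2$, and that its singular values for the $\ell^2$-norms are at least $R$.

Fix $\zeta$. There is therefore a polynomial $\psi$ of degree less than $2R^2$, of $\ell^2$-norm at most $1/R$, with $\psi(\zeta)=1$ and $\psi(\zeta')=0$ for the other $\zeta'\in\mathcal Z_R$. By Cauchy--Schwarz, $\|\psi\|\leq\sqrt2$. Put
$$\pi:=\psi^d\sum_{i=0}^{d-1}\binom{d-1+i}{i}(1-\psi)^i .$$
The sum is a truncation of the expansion of $\psi^{-d}$ in powers of $1-\psi$. Thus $\pi-1$ is divisible by $(1-\psi)^d$, and $\pi$ is divisible by $\psi^d$. Hence $\pi g=g_\zeta$. Moreover
$$\deg\pi<4dR^2,\qquad \|\pi\|\leq\big(\sqrt2\,(1+\sqrt2)\cdot4\big)^d\leq14^d .$$
So $|q_\zeta(t)|\leq14^d\mu$ for the integers $0\leq t\leq4dR^2$. Lagrange interpolation at the nodes $4R^2i$, $0\leq i<d$, now gives, for $0\leq t\leq9dR^2$,
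$$|q_\zeta(t)|\leq14^d\mu\sum_{i=0}^{d-1}\frac{(9d/4)^{d-1}}{i!\,(d-1-i)!}\leq14^d\Big(\frac{9e}{2}\Big)^d\mu\leq172^d\mu .$$
\smallskip

{\bf Step 2.} {\it An average of $g$ is very close to a polynomial.}

Put
$$\beta(x):=\frac{1+x+\cdots+x^{2R-1}}{2R},\qquad J:=\roundup{10\,d\log_2(dR)}.$$
Since $d,R\geq2$, we have $2RJ+d\leq T$ and $J\leq(dR)^3$.

Let $\zeta\in\mathcal Z_R$, $\zeta\neq1$. Then $|1-\zeta|\geq2\sin(\pi/R)\geq4/R$, so $|\beta(\zeta)|\leq1/4$. The polynomial $\nu:=\beta-\beta(\zeta)$ is divisible by $x-\zeta$, has degree less than $2R$, and satisfies $\|\nu\|\leq2$. Therefore
$$\beta^Jg_\zeta=\sum_{i=0}^{d-1}\binom Ji\beta(\zeta)^{J-i}\,\nu^ig_\zeta .$$
For $0\leq t\leq8dR^2$, the value $(\nu^ig_\zeta)(t)$ involves only values of $g_\zeta$ on $[0,9dR^2]$. By Step 1,
$$|(\beta^Jg_\zeta)(t)|\leq4^{-J}(8J)^d\,172^d\mu .$$
Let $G:=\beta^Jg$ and $Q:=\beta^Jg_1$. Then $Q$ is a polynomial of degree less than $d$. As $|\mathcal Z_R|\leq R^2$, we obtain
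\begin{equation}\label{GQ}
|G(t)-Q(t)|\leq\varepsilon\mu\quad(0\leq t\leq8dR^2),\qquad \varepsilon:=R^2\,4^{-J}(1376J)^d .
\end{equation}
\smallskip

{\bf Step 3.} {\it We have $\mu=0$.}

Since $\deg\beta^J+d\leq T$, the function $G$ vanishes at $0,1,\dots,d-1$. So $|Q|\leq\varepsilon\mu$ at these points. Interpolating $Q$ there and using \eqref{GQ} again, we get
$$G(t)\leq\big(1+(16dR^2)^{d-1}\big)\varepsilon\mu\leq(16dR^2)^d\varepsilon\mu\qquad(0\leq t\leq8dR^2).$$
The coefficients of $\beta^J$ are non-negative, their sum is $1$, and there are at most $2RJ$ of them. Choose one which is at least $1/(2RJ)$, say that of $x^{i_0}$. Then $i_0<T$. For $0\leq t<i_0$ we have $g(t)=0$. For $t\geq i_0$, the non-negativity of $g$ gives $g(t)\leq2RJ\,G(t-i_0)$. Hence
$$\mu\leq2JR^3\,(22016\,J\,dR^2)^d\,4^{-J}\mu .$$
Now $2JR^3\leq(dR)^{6.5}$, $22016\,J\,dR^2\leq(dR)^{12.5}$ and $4^J\geq(dR)^{20d}$. So the factor in front of $\mu$ is less than $1$, and $\mu=0$. By Step 1, all the $q_\zeta$ vanish.
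\end{proof}

The link with geometry is that the Riemann--Roch formula involves local indices only.

\begin{lem}\label{RR}
Let $Y$ be a smooth projective variety of dimension $e\geq1$, and $P$ a $\bQ$-divisor on $Y$. Assume that every point has a neighbourhood on which $rP$ is integral for some positive integer $r\leq R$. Then
$$t\longmapsto\chi(Y,K_Y+\roundup{tP})-\frac{P^e}{e!}\,t^e$$
is a function of type $(e,R)$.
\end{lem}

\begin{proof}
Write $P=\sum z_iE_i$ and $\roundup{tP}=tP+\sum\theta_i(t)E_i$, where $\theta_i(t)=\roundup{tz_i}-tz_i$. By Hirzebruch--Riemann--Roch, the function is a sum of terms
$$c\,t^a\,\theta_{i_1}(t)\cdots\theta_{i_s}(t),\qquad a<e,\ s\geq0,$$
where $c$ is an intersection number having $E_{i_1}\cdots E_{i_s}$ as a factor. If $c\neq0$, these divisors have a common point. Then $z_{i_1},\dots,z_{i_s}$ have a common denominator $r\leq R$. The product of the $\theta$'s has period $r$, so it is a linear combination of the functions $\zeta^t$ with $\zeta^r=1$.
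\end{proof}

\section{The cone over a polarized variety}

\subsection{Lifting from fibres}\label{lifting}\

Let $V$ be a normal projective variety and $D$ a nef and big $\bQ$-Cartier Weil divisor on $V$. Let $\psi_1,\dots,\psi_k$ ($k\geq0$) be algebraically independent rational functions of the form
$$\psi_i=f_i/g_i,\qquad f_i,g_i\in H^0(V,d_iD).$$
Put $c:=d_1+\cdots+d_k$. Take a log resolution $\tau:Y\to V$ of $(V,D)$ on which each $\psi_i$ is a morphism to $\bP^1$, and put $P:=\tau^*D$. The general fibre of $(\psi_1,\dots,\psi_k):Y\to(\bP^1)^k$ is smooth and meets the support of $P$ transversally. The restriction of $P$ to each of its components is nef and big.

\begin{lem}\label{lift}
With this notation, the following statements hold.
\begin{itemize}
\item[(1)] Let $t\geq1$ be an integer. Suppose that $h^0(F,K_F+\roundup{tP|_F})\geq2$ for the components $F$ of a general fibre. Then some ratio of two elements of $H^0(V,K_V+(t+c)D)$ is transcendental over $\bC(\psi_1,\dots,\psi_k)$.
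\item[(2)] Suppose that $k=\dim V$. For every $j\geq c+1$, the space $H^0(V,K_V+jD)$ is non-zero, and the ratios of its elements generate $\bC(V)$ over $\bC(\psi_1,\dots,\psi_k)$.
\item[(3)] Suppose that $k=\dim V$. Then $|K_V+jD|$ gives a birational map for every $j\geq c+1+\max_id_i$.
\end{itemize}
\end{lem}

\begin{proof}
Let $M_i$ be a general fibre of $\psi_i$. Put $Y_0:=Y$ and $Y_i:=M_1\cap\cdots\cap M_i$. By the Kawamata--Viehweg vanishing theorem, for $t\geq1$ and $1\leq i\leq k$,
$$H^1\Big(Y_{i-1},K_{Y_{i-1}}+\big(\roundup{tP}+\sum_{l>i}M_l\big)\big|_{Y_{i-1}}\Big)=0 .$$
The normal bundle of $Y_i$ in $Y_{i-1}$ is the restriction of $M_i$. So successive adjunction gives a surjection
\begin{equation}\label{surj}
H^0\Big(Y,K_Y+\roundup{tP}+\sum_iM_i\Big)\longrightarrow H^0\big(Y_k,K_{Y_k}+\roundup{tP|_{Y_k}}\big).
\end{equation}
On the left we may replace $M_i$ by the polar divisor of $\psi_i$ on $Y$. The image of this divisor in $V$ is at most $\dv(g_i)+d_iD$. Hence multiplication by $g_1\cdots g_k$ embeds the left side in $H^0(V,K_V+(t+c)D)$, and this embedding preserves ratios.

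In case (1), the map defined by the left side of \eqref{surj} is non-constant on the components of a general fibre. A function algebraic over $\bC(\psi_1,\dots,\psi_k)$ is constant on them. This proves (1).

In case (2), $Y_k$ is a non-empty finite set, and \eqref{surj} shows that its points are separated. This proves (2).

For (3), multiply a non-zero element of $H^0(V,K_V+(j-d_i)D)$ by $f_i$ and by $g_i$. This exhibits each $\psi_i$ as a ratio of elements of $H^0(V,K_V+jD)$, and we conclude by (2).
\end{proof}

\subsection{Set up for the cone}\label{cone}\

Let $X$, $L$, $q$ and $R$ be as in Theorem \ref{pol}. Let $z$ be an indeterminate, and put
$$A_m:=H^0(X,mL)\,z^m,\qquad A:=\bigoplus_{m\geq0}A_m,\qquad A_{\leq m}:=\bigoplus_{j\leq m}A_j .$$
Consider the relative spectra
$$W_0:=\Spec_X\bigoplus_{j\geq0}\OO_X(jL)z^j,\qquad W_\infty:=\Spec_X\bigoplus_{j\leq0}\OO_X(jL)z^j .$$
They glue along $\Spec_X\bigoplus_{j\in\bZ}\OO_X(jL)z^j$ to a normal projective variety $W$ of dimension $n+1$, with function field $\bC(X)(z)$. The grading defines an action of $\Gm$ on $W$.

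The projection $p:W\to X$ has one-dimensional fibres, and it is a $\bP^1$-bundle over the smooth locus of $X$. So divisors on $W$ can be computed over that locus. There are two disjoint sections $Z_0\subset W_0$ and $Z\subset W_\infty$, and
\begin{equation}\label{divz}
\dv(z)=Z_0-Z+p^*L .
\end{equation}

\begin{lem}\label{W}
The variety $W$ has the following properties.
\begin{itemize}
\item[(1)] The prime divisor $Z$ is $\bQ$-Cartier, nef and big, and $R(Z)\leq R$.
\item[(2)] $H^0(W,mZ)=A_{\leq m}$ for $m\geq0$.
\item[(3)] There is a rational $(n+1)$-form $\omega$, which is an eigenvector for $\Gm$, such that division by $\omega$ embeds $H^0(W,K_W+mZ)$ in $A_{\leq m}$ for all $m\geq0$.
\end{itemize}
\end{lem}

\begin{proof}
(1) If $rL=\dv(g)$ on an open set $U\subset X$, then $rZ$ is the divisor of $g/z^r$ on $W_\infty\cap p^{-1}(U)$. This gives the bound for $R(Z)$. By \eqref{divz}, $Z|_Z$ is $\bQ$-linearly equivalent to $L$ under the isomorphism $Z\cong X$. So the effective divisor $Z$ is nef, and $Z^{n+1}=L^n>0$.

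(2) The ring of regular functions on $W_0=W\setminus Z$ is $A$. A non-zero element of $A_j$ has a pole of order $j$ along $Z$.

(3) By hypothesis there is a rational $n$-form $\sigma$ on $X$ with $\dv(\sigma)\leq qL$. Put $\omega:=z^{-q}\,\frac{dz}{z}\wedge\sigma$. By \eqref{divz},
$$\dv(\omega)=-(1+q)Z_0-(1-q)Z-p^*\big(qL-\dv(\sigma)\big)\leq0 .$$
Thus $\dv(f\omega)+mZ\geq0$ implies $\dv(f)+mZ\geq0$, and we apply (2).
\end{proof}

\subsection{Proof of Theorem \ref{pol}(1)}\label{gen}\

Let $T$ be the number in Theorem \ref{gap} for $d=n+1$. Put
$$t_0:=2T+1,\qquad d_i:=2^{i-1}t_0,\qquad N_0:=2^{n+1}t_0 .$$
Then $t_0\leq45(n+1)R\log_2((n+1)R)$, so $N_0\leq N$.

We construct by induction algebraically independent homogeneous elements $f_1,\dots,f_{n+1}\in A$ with $\deg f_i\leq d_i$. Suppose that $f_1,\dots,f_k$ have been found, where $0\leq k\leq n$. Since $1\in H^0(W,d_iZ)$, we may apply Subsection \ref{lifting} with $V=W$, $D=Z$ and $\psi_i=f_i/1$. Let $F$ be a component of a general fibre, so that $1\leq\dim F\leq n+1$. Put
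$$h(t):=\chi\big(F,K_F+\roundup{tP|_F}\big),\qquad g(t):=h(t+1)-h(t).$$
These functions have three properties.
\begin{itemize}
\item[(i)] If $rZ$ is Cartier at a point of $W$, then $rP$ is integral over a neighbourhood of that point. By Lemmas \ref{W}(1) and \ref{RR}, $g$ has type $(n+1,R)$.
\item[(ii)] For $t\geq1$ we have $h(t)=h^0(F,K_F+\roundup{tP|_F})$, by Kawamata--Viehweg vanishing. Since $P|_F$ is effective, $g(t)$ is a non-negative integer for $t\geq1$.
\item[(iii)] Since $P|_F$ is big, $h(t)$ is unbounded. So $g\not\equiv0$.
\end{itemize}
By Theorem \ref{gap}, $g$ is positive somewhere in $[1,T]$ and somewhere in $[T+1,2T]$. Hence $h(t_0)\geq2$.

Note that $t_0+d_1+\cdots+d_k=d_{k+1}$. By Lemmas \ref{lift}(1) and \ref{W}(3), some ratio of elements of $A_{\leq d_{k+1}}$ is transcendental over $\bC(f_1,\dots,f_k)$. The same is then true of some homogeneous element $f_{k+1}\in A_{\leq d_{k+1}}$. This completes the induction.

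Finally, $1+d_1+\cdots+d_{n+1}\leq N_0$. By Lemmas \ref{lift}(2) and \ref{W}(3), the space $A_{\leq N_0}$ generates the field $\bC(W)$. In particular, it generates the fraction field of $A$. \qed

\section{Proof of Theorem \ref{pol}: birationality}

We keep the notation of Subsections \ref{cone} and \ref{gen}.

\subsection{From many degrees to one}\

A birational map on $X$ needs many sections of a single degree. Raising two sections to powers of equal degree costs a factor $N_0$, and this loss is real on a weighted projective space. The next proposition shows that it can be avoided when $X$ is not ruled.

\begin{prop}\label{homog}
Let $N_0$ be a positive integer such that $A_{\leq N_0}$ generates $\bC(W)$. If $X$ is not ruled, there are $n$ algebraically independent functions on $X$, each of which is a ratio of two elements of $A_m$ for some $m\leq(n+3)N_0$.
\end{prop}

\begin{proof}
Put $E:=A_{\leq N_0}$, and let $B\subset A$ be the subalgebra generated by $E$. The space $E$ defines a birational map $\phi$ from $W$ onto a subvariety $\Sigma$ of $\bP:=\Proj\Sym E$. The open part of $\Sigma$ where the coordinate $1\in E$ does not vanish is $\Spec B$.
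\smallskip

{\bf Step 1.} {\it The variety $\Sigma$ is determined by the multiplication of $A$ in degrees at most $(n+3)N_0$.}

Take a $\Gm$-equivariant resolution $Y\to W$ on which $\phi$ is a morphism. Let $H$ be the pullback of the hyperplane defined by $1\in E$. Its image in $W$ is at most $N_0Z$. Put
$$\mathcal F:=\phi_*\omega_Y,\qquad M_j:=H^0(\bP,\mathcal F(j))=H^0(Y,K_Y+jH).$$
By Lemma \ref{W}(3), division by $\omega$ identifies $M_j$ with a subspace of $A_{\leq jN_0}$. This subspace is graded, because it is stable under $\Gm$. The natural map $E\otimes M_j\to M_{j+1}$ is the multiplication of $A$.

By the vanishing theorems of Grauert--Riemenschneider and Kawamata--Viehweg, $H^i(\bP,\mathcal F(j))=0$ for $i,j\geq1$. As $\dim\Sigma=n+1$, the sheaf $\mathcal F$ is $(n+2)$-regular. It therefore has a linear presentation \cite[Section 1.8]{Laz}:
\begin{equation}\label{pres}
\mathcal R\otimes\OO_\bP(-1)\longrightarrow M_{n+2}\otimes\OO_\bP\longrightarrow\mathcal F(n+2)\longrightarrow0,
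\end{equation}
where $\mathcal R:=\ker(E\otimes M_{n+2}\to M_{n+3})$. The support of $\mathcal F$ is $\Sigma$.
\smallskip

{\bf Step 2.} {\it A diagonalizable group acts on $\Spec B$.}

Let $S$ be the set of integers $m$ with $0\leq m\leq(n+3)N_0$ and $A_m\neq0$. Since $A$ is a domain, $a+b\in S$ whenever $a,b\in S$ and $a+b\leq(n+3)N_0$. Define the algebraic group
$$\bT:=\{\chi:S\to\bC^*\ \mid\ \chi(a+b)=\chi(a)\chi(b)\text{ whenever }a,b,a+b\in S\}.$$
Let $\chi$ act on $A_m$ by the scalar $\chi(m)$. This defines actions on $E$, $M_{n+2}$ and $M_{n+3}$, for which the multiplication map is equivariant. So $\mathcal R$ is stable, and the first map in \eqref{pres} is equivariant. The support $\Sigma$ of its cokernel is therefore stable under $\bT$.

Let $\overline\bT$ be the image of $\bT$ in $\mathrm{GL}(E)$. It fixes $1\in E$, so it acts on $B$ by ring automorphisms, and the action is faithful. It contains the group $\Gm$ which defines the grading.

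We claim that $\dim\overline\bT=1$. Otherwise its identity component is a torus of dimension at least $2$ acting faithfully on $\Spec B$. Every character of this torus is then the weight of a rational function. So the quotient torus by $\Gm$, which has positive dimension, acts faithfully on the field $\bC(W)^{\Gm}=\bC(X)$. A variety with a faithful birational action of a non-trivial torus is ruled. This is a contradiction.
\smallskip

{\bf Step 3.} {\it The maps given by $|mL|$, $m\in S$, are jointly generically finite.}

Choose a dense affine open set $U\subset X$, disjoint from the support of $L$, on which no $A_m$ with $m\in S$ has a base point. For $x\in U$, let $\ev_x:A\to\bC$ be the ring homomorphism $fz^m\mapsto f(x)$. Its restriction to $B$ is a point of $\Spec B$.

Every element of $\bC(X)$ is a ratio of two homogeneous elements of $B$ of the same degree. After shrinking $U$, we may assume that finitely many such ratios, with denominators vanishing nowhere on $U$, separate the points of $U$. Then distinct points of $U$ give distinct $\Gm$-orbits in $\Spec B$.

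Suppose that $x,y\in U$ have the same image under the map given by $|mL|$ for every $m\in S$. Then there are constants $\chi(m)\in\bC^*$ with
$$\ev_y|_{A_m}=\chi(m)\,\ev_x|_{A_m}\qquad(m\in S).$$
Evaluating on a product of two elements which do not vanish at $x$, we see that $\chi\in\bT$. So $\ev_y|_B$ lies in the $\overline\bT$-orbit of $\ev_x|_B$. By Step 2, this orbit is a finite union of $\Gm$-orbits. Thus, for given $x$, there are finitely many $y$. The ratios of elements of the spaces $A_m$, $m\in S$, therefore generate a field of transcendence degree $n$.
\end{proof}

\subsection{Proof of Theorem \ref{pol}(2) and (3)}\

Suppose that we have $n$ algebraically independent functions on $X$, each a ratio of two elements of some $A_m$ with $m\leq M$. By Lemma \ref{lift}(3), applied with $V=X$ and $D=L$, the system $|K_X+jL|$ gives a birational map for $j\geq(n+1)M+1$. Since $|qL-K_X|\neq\emptyset$, so does $|(j+q)L|$. As $q\leq1$, we conclude that
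\begin{equation}\label{final}
|mL|\text{ gives a birational map for all }m\geq(n+1)M+2 .
\end{equation}

If $X$ is not ruled, Proposition \ref{homog} allows $M=(n+3)N_0$. Since
$$(n+1)(n+3)N_0+2\leq(n+2)^2N,$$
this proves (2).

In general, let $e_i\leq N_0$ be the degree of the element $f_i$ of Subsection \ref{gen}. It is positive, as $A_0=\bC$. The $n$ functions $f_i^{e_1}/f_1^{e_i}$, $2\leq i\leq n+1$, lie in $\bC(X)$ and are algebraically independent. So \eqref{final} holds with $M=N_0^2$. This proves (3). \qed

\section{Minimal varieties of general type}

\subsection{The canonical stability index}\

A minimal variety of general type is not ruled. Theorem \ref{main}(1) is thus Theorem \ref{pol}(2) with $L=K_X$ and $q=1$.

For Corollary \ref{cor}, put $R=\max\{2,R(X)\}$. If $R>\rho$ there is nothing to prove. Otherwise, replace $R$ by $\rho$ inside the logarithm in Theorem \ref{main}(1). For the last assertion take $\rho=r_n$. Since $r_n\geq2^{2^{(n-2)/2}}$ by \cite{ETW}, the denominator is $r_n^{\,o(1)}$.

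\begin{rem}
Xu and Zhuang \cite{XZ} proved that $r_x(K_X)\leq n^n/\widehat{\mathrm{vol}}(x,X)$, where $\widehat{\mathrm{vol}}$ is the normalized volume. So Corollary \ref{cor} also says that a small global volume forces a small local one. If $\Vol(X)=v\leq1/2$, then some point satisfies $\widehat{\mathrm{vol}}(x,X)\leq n^{O(n)}\,v^{1/n}\log_2(1/v)$.
\end{rem}

\subsection{Proof of Theorem \ref{main}(2)}\label{nonvan}\

On $X$ itself, Serre duality controls the sign of the Hilbert function at negative integers. This allows an exact argument, with no logarithm.

Put $p(m):=\chi(X,\OO_X(mK_X))$ for $m\in\bZ$, and take a log resolution $\tau:Y\to X$ of $(X,K_X)$. Since $X$ is terminal, the relative Kawamata--Viehweg vanishing theorem gives
$$p(m)=\chi\big(Y,K_Y+\roundup{(m-1)\tau^*K_X}\big).$$
By Lemma \ref{RR}, $p$ has type $(n+1,R)$. For $m\geq2$ we have $p(m)=P_m(X)$. The sheaves $\OO_X(mK_X)$ are Cohen--Macaulay \cite[Corollary 5.25]{KM}, so $p(1-m)=(-1)^np(m)$.

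For $0\leq j\leq n+3$ put $x_j:=\frac12+\big(j-\frac{n+3}{2}\big)R$, and define
$$\Phi(x):=\frac{x(x-1)\,\sin^2\big(\pi(x-x_0)/R\big)}{(x-x_0)(x-x_1)\cdots(x-x_{n+3})}.$$
This is an entire function of exponential type $2\pi/R$. It satisfies $\Phi(0)=\Phi(1)=0$ and $\Phi(1-x)=(-1)^n\Phi(x)$.

Let $0\leq k\leq n$. Then $x^k\Phi(x)=O(|x|^{-2})$ on the real line. By the Paley--Wiener theorem, the continuous function
$$\xi\longmapsto\int_\bR x^k\Phi(x)\,e^{-2\pi\sqrt{-1}\,x\xi}\,dx$$
vanishes for $|\xi|\geq1/R$. It also vanishes at $\xi=0$. Indeed, by partial fractions, $x^k\Phi(x)$ is a linear combination of the functions $\sin^2(\pi(x-x_j)/R)/(x-x_j)$. Each of these is odd about $x_j$, so its integral has principal value zero.

Every element of $\mathcal Z_R$ other than $1$ has argument at distance at least $1/R$ from $\bZ$. Poisson summation therefore gives $\sum_{m\in\bZ}\Phi(m)\,m^k\zeta^m=0$ for all $\zeta\in\mathcal Z_R$ and $0\leq k\leq n$. Hence
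$$0=\sum_{m\in\bZ}\Phi(m)\,p(m)=2\sum_{m\geq2}\Phi(m)\,P_m(X).$$
The terms with $m\geq x_{n+3}$ are non-negative. Infinitely many of them are positive, because $R\geq2$ and $P_m(X)>0$ for $m\gg0$. So some term with $2\leq m<x_{n+3}=\frac12((n+3)R+1)$ is non-zero. \qed

\subsection{Examples}\

The first example is a hypersurface of the kind introduced by Esser, Totaro and Wang \cite{ETW}. We include the short verification.

\begin{exmp}\label{ex1}
Let $s_0=2$, $s_{i+1}=s_i(s_i-1)+1$ be Sylvester's sequence. Let $n=2k+1$ with $k\geq1$, and put $b:=s_0s_1\cdots s_k$ and $a_i:=b/s_i$. Then $b\geq2^{2^k}$ and $\sum_{i=0}^k1/s_i=1-1/b$. Consider a general hypersurface
$$X=X_{2b}\subset\bP(a_0,a_0,a_1,a_1,\dots,a_k,a_k,1).$$
All the weights divide $2b$, so $X$ is quasi-smooth, and $K_X=\OO_X(1)$.

A non-trivial element of the stabilizer of a point has the form $e^{2\pi\sqrt{-1}\,j/b}$ with $0<j<b$. Its age is $2\sum_i\{j/s_i\}+j/b$, where $\{\cdot\}$ denotes the fractional part. Since $\sum_i\{j/s_i\}\equiv-j/b\pmod1$, the age is at least $2-j/b>1$. By the Reid--Tai criterion \cite{Reid}, $X$ is terminal. So $X$ is minimal.

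The index of $K_X$ at a point is the order of its stabilizer. The largest order is $a_0=b/2$, which occurs where $X$ meets the line $\bP(a_0,a_0)$. For $m<a_0$, the sections of $mK_X$ involve only $n$ of the $n+2$ variables, so they do not give a birational map. Therefore
$$r_s(X)\geq R(X)=b/2\geq2^{2^k-1}.$$
On the other hand $\log_2R(X)=2^{O(n)}$, so Theorem \ref{main}(1) gives $r_s(X)\leq2^{O(n)}R(X)$. The product of $X$ with a curve of genus $2$ gives the same conclusions in dimension $n+1$.
\end{exmp}

\begin{exmp}\label{ex2}
Let $a\geq3$ be odd, $X=\bP(a,a+1,a+2)$ and $L=\OO_X(1)$. Then $|-K_X|\neq\emptyset$ and $R(L)=a+2$. A product of $k$ variables has degree between $ka$ and $k(a+2)$. It follows that $|mL|=\emptyset$ for $m=\frac12a(a-1)-1$. So the exponent $2$ of $R$ in Theorem \ref{pol}(3) cannot be lowered, and the hypothesis that $X$ is not ruled cannot be removed from Theorem \ref{pol}(2).
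\end{exmp}

The factor $2^n$ enters only in Subsection \ref{gen}, where each new function may double the degree. The non-vanishing statement in Theorem \ref{main}(2) has no such factor, which suggests the following question.

\begin{question}
Is there a polynomial $C(n)$ such that $r_s(X)\leq C(n)\,R(X)$ for every minimal projective $n$-fold $X$ of general type?
\end{question}

\end{document}
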